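# The main gap for ℵ₁-saturated models of a countable theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shelah's main gap for the ℵ₁-saturated models of an arbitrary complete countable theory. The principal new result is a structure theorem: if the theory is stable with NDOP and NDIDIP, then every ℵ₁-saturated model is prime, among such models, over an independent tree of small models of height at most ω.

## 1. Introduction

Let $T$ be a complete countable theory with infinite models. An *a-model* is an $\aleph_1$-saturated model of $T$, and *a-prime* means prime in this class. Let $I_a(\lambda,T)$ be the number of isomorphism types of a-models of size $\lambda$.

Baldwin and Shelah [BS] construct prime models over independent trees in an axiomatic setting. Their stated aim is to show that, in a manageable class, *every* model is prime over such a tree. A motivating example is the class of a-models of a strictly stable theory. The main gap for a-models is Question 4.1(1) of Shelah's problem list [Sh2], and he records it as open in 2023 [Sh3].

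The best previous results known to me are the following.

- Shelah proved the main gap for sufficiently saturated models of superstable theories [Sh1], [Sh, Ch. X].
- Hart, Pillay and Starchenko proved it for 1-based theories [HPS]; see also Hyttinen [Hy].
- Laskowski and Shelah characterized the stable theories whose *saturated* models have decompositions [LS].
- Hernandez proved that nonorthogonal indiscernible sets have a common part [He]. As [Sh2] notes, this did not settle the problem.

For stable $T$ we use three dividing lines.

- **NDOP:** if a-models $M_1,M_2$ are independent over a common a-submodel, then every nonalgebraic type over the a-prime model over $M_1\cup M_2$ is nonorthogonal to $M_1$ or to $M_2$.
- **NDIDIP:** if $(M_n)_{n<\omega}$ is an increasing chain of a-models, then every nonalgebraic type over the a-prime model over its union is nonorthogonal to some $M_n$.
- $T$ is **deep** if there are countable models $A_0\prec A_1\prec\cdots$ such that each $\operatorname{tp}(A_{n+1}/A_n)$ has weight one and, for $n\ge1$, is orthogonal to $A_{n-1}$. Otherwise $T$ is **shallow**.

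Write $\nu^-$ for the predecessor of $\nu$. A *normal tree* is a family $(N_\eta)$, indexed by a subtree of some $\lambda^{<\omega}$, such that:

- $N_\emptyset$ is a-prime over $\emptyset$;
- every other $N_\nu$ is a-prime over $N_{\nu^-}\cup\{a_\nu\}$, for an imaginary $a_\nu\notin N_{\nu^-}$;
- the $a_\nu$ with $\nu^-=\eta$ are independent over $N_\eta$, and, if $\eta\ne\emptyset$, their types over $N_\eta$ are orthogonal to $N_{\eta^-}$.

Such a tree is independent, and its models have size at most $2^{\aleph_0}$.

**Theorem A.** *If $T$ is stable with NDOP and NDIDIP, then every a-model is a-prime over a normal tree.*

**Theorem B (main gap).**

1. *If $T$ is stable and shallow, with NDOP and NDIDIP, there is $\delta<\omega_1$ such that $I_a(\aleph_\alpha,T)\le\beth_\delta(|\alpha|+\aleph_0)$ for all $\alpha$.*
2. *Otherwise $I_a(\lambda,T)=2^\lambda$ whenever $\lambda=\lambda^{\aleph_1}>(2^{\aleph_0})^+$. For stable $T$, it suffices that $\lambda=\lambda^{\aleph_0}>(2^{\aleph_0})^+$.*

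The new content is Theorem A and Theorem B(1). Part (2) uses Shelah's results and methods.

The obstacle has been the lack of regular types. Call a type *diffuse* if it is orthogonal to every type of weight one. We show that NDIDIP lets parts of types descend to submodels and forbids trivial diffuse types (§4). With NDOP, diffuse types then have depth zero (§5). We build a tree from weight-one types alone, and absorb the rest of the model into leaves (§6).

## 2. Conventions and standard facts

Until §7, $T$ is stable. We work in $\mathfrak C^{eq}$, and $\downarrow$ denotes independence.

Types are global, and $\operatorname{stp}(c/A)$ is identified with its global nonforking extension. A type $p$ is *over* $A$ if it is definable over $\operatorname{acl}(A)$; then $A$ is a *base* for $p$. We write $p|A$ for its restriction to $\operatorname{acl}(A)$, $p|\Delta$ for its $\Delta$-part, and $p^{(m)}$ for its Morley power. The notation $p\perp A$ means that $p$ is orthogonal to all types over $A$.

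Types have countably many variables, except for explicitly displayed types of larger sets, to which orthogonality statements extend by finite character. A type is *finitary* if it has one imaginary variable. For an a-model $N$, we write $N[C]$ for an a-prime model over $NC$.

We use the following facts from [Sh, Chs. II–V, X.1] and [P, Ch. 1].

**(F1)** A countable tuple has no forking chain of length $\omega_1$. An independent family over $A$ becomes independent from $C$ over $A$ after deleting at most $|C|+\aleph_0$ members.

Suppose $c$ is countable and a nonempty family of countable sets is closed under countable increasing unions. By (F1), it has a member $B$ with $c\downarrow_B B'$ for all larger members $B'$. We call $B$ *maximal for $c$*.

**(F2)** Orthogonality is preserved under products and under passing to dominated types. Moreover:

- Types $p,q$ over $A$ are orthogonal iff all realizations of $p^{(\omega)}|A$ and $q^{(\omega)}|A$ are independent over $A$. Over an a-model, first powers suffice.
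- If $p$ is over $B$, $p\perp A$ and $B\downarrow_A C$, then $p\perp AC$.
- If $p$ is over $B$ and $p\not\perp A$, then $p\not\perp\sigma p$ whenever $\sigma$ fixes $\operatorname{acl}(A)$ and $\sigma B\downarrow_A B$.

By (F1), a type is nonorthogonal to only countably many members of a pairwise orthogonal family.

**(F3)** A-prime models exist and are unique.

- (a) An a-model $M\supseteq B$ is a-prime over $B$ iff it is a-atomic over $B$ and contains no $B$-indiscernible set of size $\aleph_2$. In that case every subset of size $\aleph_1$ lies in some $C\subseteq M$ of size $\aleph_1$ such that $M$ is a-atomic over $BC$.
- (b) $C$ dominates $N[C]$ over $N$. If $c,d$ are countable and $c$ dominates $cd$ over $N$, then $\operatorname{tp}(d/Nc)$ is a-isolated. If $\operatorname{tp}(d/NC)$ is a-isolated, then $N[Cd]$ is a-prime over $NC$.
- (c) If $C\downarrow_N D$, then $N[C][D]$ is a-prime over $NCD$, as is the a-prime model over $N[C]\cup N[D]$. By uniqueness, every $N[CD]$ has both forms. The same holds for iteration along an independent sequence, taking a-prime models over unions at limits.

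**(F4)** If $w\not\perp p$ are over an a-model $N$ and $w$ has weight one, then $N[c]$ realizes $w|N$ for every $c\models p|N$. A type of finite weight is domination equivalent to a finite product of weight-one types.

**(F5)** If $p$ is over a model $A$, $p'|A=p|A$ and $p'|\chi\ne p|\chi$, then $p'|\chi$ has smaller local rank. Given $p$ and $\varphi(x_1,\dots,x_m;y)$, there is a finite $\Delta$ such that $p'|\Delta=p|\Delta$ implies $p'^{(m)}|\varphi=p^{(m)}|\varphi$.

Finally, if $A\subseteq B$ and $A$ is a model, the condition $y\downarrow_A B$ is a partial type over $B$.

## 3. Parts of types

For a class $\mathcal P$ of types, write $r\le\mathcal P$ if every type orthogonal to all members of $\mathcal P$ is orthogonal to $r$. Write $r\le p$ for $r\le\{p\}$. This relation is transitive. A type dominated by a product of members of $\mathcal P$ is $\le\mathcal P$.

A *part* of $p$ is a nonalgebraic $r\le p$. A part of $p$ is nonorthogonal to $p$, and every nonalgebraic type has a finitary part.

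The first lemma is a form of Hernandez's theorem. We give a direct proof.

**Lemma 3.1.** *Nonorthogonal types have a common part.*

*Proof.* Let $p\not\perp q$. Choose a countable base $A_0$ and realizations $a\models p|A_0$, $b\models q|A_0$ dependent over $A_0$.

Consider countable pairs $(A,d)$ with $A\supseteq A_0$, $b\downarrow_{A_0}A$ and $\operatorname{stp}(d/A)\perp p$. Say that $(A',d')$ extends $(A,d)$ if $A\subseteq A'$, $d\subseteq d'$ and $d\downarrow_A A'$. Countable chains have unions. So there is a pair $(A,d)$ such that
$$b\downarrow_{Ad}A'd'\quad\text{for all its extensions }(A',d').\tag{1}$$
Arrange $a\downarrow_{A_0b}Ad$. Then $a\models p|A$, $a\not\downarrow_A b$ and $a\downarrow_A d$.

Choose $B\supseteq A$ maximal for $a$ subject to
$$b\downarrow_A B,\qquad d\downarrow_A Ba.\tag{2}$$
The type $r=\operatorname{stp}(a/B)$ is nonalgebraic, since $a\not\downarrow_A b$. We show that $r\perp u$ whenever $u\perp p$ or $u\perp q$.

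Otherwise there are a countable base $B_1\supseteq B$ for such a $u$, with $B_1\downarrow_B a$, and $e\models u|B_1$ with $e\not\downarrow_{B_1}a$. Conjugating over $\operatorname{acl}(Ba)$, arrange $B_1e\downarrow_{Ba}bd$. Then $b\downarrow_A B_1$ and $d\downarrow_A B_1ea$.

If $u\perp q$, then $b\downarrow_A B_1e$. If $u\perp p$, then $(B_1,de)$ extends $(A,d)$, and (1) together with $d\downarrow_A B_1e$ again gives $b\downarrow_A B_1e$. Thus $B_1e$ satisfies (2), contradicting maximality. ∎

**Corollary 3.2.** *Let $r$ be nonalgebraic.*

- *(a) If every part of $r$ is nonorthogonal to a member of $\mathcal P$, then $r\le\mathcal P$.*
- *(b) If every part of $r$ has a part in $\mathcal P$, then $r\le\mathcal P_0$ for a countable $\mathcal P_0\subseteq\mathcal P$ consisting of parts of $r$.*

*Proof.* For (a), if $u\not\perp r$, apply the hypothesis to a common part of $u$ and $r$. For (b), take a maximal pairwise orthogonal family of parts of $r$ in $\mathcal P$. It is countable, and (a) applies. ∎

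**Lemma 3.3.** *Let $N\subseteq M$ be a-models and let $t$ be over $N$. Let $\pi$ be a partial type over a countable subset of $M$, consistent with $t|N$. If $M$ omits $t|N\cup\pi$, there are a countable $A\subseteq M$ and a type $s\not\perp t$ such that*
$$s\perp\operatorname{tp}(M/N')\quad\text{for every a-model }N'\text{ with }NA\subseteq N'\subseteq M.$$

*Proof.* By (F1) and compactness, extend $\pi$ to a complete type $\pi'$ over a countable algebraically closed $A\subseteq M$ such that $t|N\cup\pi'$ is consistent and all its realizations are independent from $M$ over $A$. Enlarge $A$ so that $t$ is over $A_0=A\cap N$ and $A\downarrow_{A_0}N$. Let $s$ be the nonforking extension of $\pi'$. Every realization of $s|N'$ realizes $t|N\cup\pi'$, which proves the displayed assertion.

Realize $\pi'$ by $c_0\in M$. As $c_0\not\models t|N$, we have $c_0\not\downarrow_{A_0}e$ for some $e\in N$. Extend $c_0$ to a Morley sequence $(c_i)$ in $\operatorname{stp}(c_0/A_0e)$, with $(c_i)_{i>0}\downarrow_{A_0e}Ac_0$. By (F1), this sequence is not independent over $A_0$.

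Let $k$ be least such that $c_0,\dots,c_k$ are dependent over $A_0$. Since $c_1\dots c_ke\downarrow_{A_0}A$, the tuple $(c_1,\dots,c_k)$ realizes $t^{(k)}|A$ and forks with $c_0$ over $A$. Hence $s\not\perp t$. ∎

**Corollary 3.4.** *Let $N,M,t,\pi$ be as in the first two sentences of Lemma 3.3. Suppose $t\le\mathcal P$, where each $p\in\mathcal P$ is over $N$ and has an uncountable Morley sequence over $N$ in $M$. Then $M$ realizes $t|N\cup\pi$.*

*Proof.* Otherwise take $s,A$ from the lemma, and let $N'=N[A]\subseteq M$. By (F1) and domination, $M$ realizes each $p|N'$. So $s$ is orthogonal to all of $\mathcal P$, and hence to $t$. ∎

The next three lemmas let us shrink a type while keeping finitely many of its definitions.

**Lemma 3.5.** *For each finite $\Delta$ there is $n(\Delta)\ge1$ such that, if $(Y_i)$ is independent over $A$, then $\operatorname{stp}(b/AY_i)|\Delta\ne\operatorname{stp}(b/A)|\Delta$ for at most $n(\Delta)$ indices.*

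*Proof.* Let $\varphi_i(x,e_i)$ witness the changes. Choose the $e_i$ successively, with $e_i$ independent over $AY_i$ from $b$, all the $Y_j$ and the earlier $e_j$. Then the $e_i$ are independent over $A$, and $\varphi_i(b,e_i)$ has the truth value opposite to that prescribed by $\operatorname{stp}(b/A)$.

For a set $S$ of these indices, the global type $\operatorname{stp}(b/A(e_i)_{i\in S})$ gives the opposite value exactly on $S$. Thus each $\varphi\in\Delta$ shatters the $e_i$ belonging to it. Stability bounds their number. ∎

**Lemma 3.6.** *Let $r$ be finitary and over $A$, let $\Delta$ be finite, and suppose $r\le\{p_i:i<\omega\}$. There is $r'$ with $r'|A=r|A$ and $r'|\Delta=r|\Delta$ such that $r'\le\{p_i:i\in F\}$ for some $F$ with $|F|\le n(\Delta)$.*

*Proof.* Take an a-model $N\supseteq A$ that is a base for all the $p_i$. Take independent Morley sequences $Z_i$ of $p_i$ over $N$, each of length $\omega_1$, with union $Z$. By Corollary 3.4, some $b\in N[Z]$ realizes $r|N$. Write $N[Z]=N_k[Z_{<k}]$, where $N_k=N[Z_{\ge k}]$. Then $\operatorname{tp}(b/N_k)\le\{p_i:i<k\}$.

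One of these types has the same $\Delta$-part as $r$. Otherwise, for one $\varphi\in\Delta$ and infinitely many $k$, some $e_k\in N_k$ satisfies
$$\varphi(b,y)\leftrightarrow\neg d_r\varphi(y).$$
Since $e_k\downarrow_N Z_{<k}$, compactness gives a solution $e\downarrow_N Z$. It forks with $b$ over $N$, contradicting domination.

So some finite $F$ admits an $r'$. Choose $F$ of least size, and repeat the construction for $r'$ and $(p_i)_{i\in F}$. For $i\in F$, write the resulting model as $N^i[(Z_j)_{j\ne i}]$, where $N^i=N[Z_i]$. The $N^i$ are independent over $N$. If $|F|>n(\Delta)$, some $\operatorname{tp}(b/N^i)$ has the same $\Delta$-part as $r'$. Then $F\setminus\{i\}$ suffices, a contradiction. ∎

**Lemma 3.7.** *Let $r$ be finitary and over a countable $B$, and let $b\models r|B$. Let $Z_0,\dots,Z_{n(\Delta)}$ be finite tuples independent over $B$. For some $i$, there is $r'\le r$ extending $\operatorname{tp}(b/BZ_i)$ with $r'|\Delta=r|\Delta$.*

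*Proof.* Choose $B'\supseteq B$ maximal for $\bar Z$ subject to $b\downarrow_B B'$ and to the independence of the $Z_i$ over $B'$.

Then $\operatorname{stp}(Z_i/B')\le r$. Otherwise there are $u\perp r$, a countable base $B_1\supseteq B'$ for $u$ with $B_1\downarrow_{B'}Z_i$, and $e\models u|B_1$ forking with $Z_i$ over $B_1$. Arrange $B_1e\downarrow_{B'Z_i}b\bar Z$. The $Z_j$ remain independent over $B_1e$, and orthogonality gives $b\downarrow_B B_1e$. This contradicts maximality.

Take an a-model $N\supseteq B'$ with $N\downarrow_{B'}b\bar Z$, and a Morley sequence $Z_*$ of $r$ over $N\bar Z$ of length $\omega_1$. By Corollary 3.4, some $b'\in N[\bar ZZ_*]$ realizes $r|N\cup\operatorname{tp}(b/B'\bar Z)$.

For each $i$, write this model as $N_i[Z_*(Z_j)_{j\ne i}]$, where $N_i=N[Z_i]$. Then $\operatorname{tp}(b'/N_i)\le r$. Apply Lemma 3.5 to the independent models $N_i$. ∎

Call $p$ *trivial* if, whenever $B$ is a base for $p$, $c\models p|B$, and $c,X,Y$ are pairwise independent over $B$, they are independent over $B$.

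**Lemma 3.8.** *Parts of trivial types are trivial.*

*Proof.* Let $t\le p$ with $p$ trivial. After a free extension of the base, consider $c\models t|N$ and $X,Y$, pairwise independent over an a-model $N$ that is a base for both types. By Corollary 3.4, a Morley sequence $J$ of $p$ dominates $c$ over $N$. Arrange $J\downarrow_{Nc}XY$. Then $J\downarrow_N X$ and $J\downarrow_N Y$. Applying triviality successively along $J$ gives $J\downarrow_N XY$. Hence $c\downarrow_N XY$. ∎

## 4. Two consequences of NDIDIP

Assume NDIDIP in this section. We use it in the following form.

**(∗)** *A nonalgebraic type over the union $A_\infty$ of a chain $(A_k)_{k<\omega}$ is nonorthogonal to some $A_k$.*

To see this, choose increasing a-models $M_k\supseteq A_k$ with $M_k\downarrow_{A_k}A_\infty$, and apply NDIDIP and (F2).

We shall contradict (∗) by constructing generic limits of types. Descriptive set-theoretic methods were applied to strictly stable theories in [LS].

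A *condition* is a triple $(A,r,\Delta)$, where $A$ is a countable model, $r$ is a nonalgebraic finitary type over $A$, and $\Delta$ is finite and contains $x=y$. It is *extended* by a condition $(A',r',\Delta')$ if
$$A\subseteq A',\quad\Delta\subseteq\Delta',\quad r'|A=r|A,\quad r'|\Delta=r|\Delta,\quad r'\le r.$$
To *freeze* $\varphi(x_1,\dots,x_m;y)$ is to enlarge $\Delta$ so that $r^{(m)}|\varphi$ is the same in all extensions. This is possible by (F5).

A *forking formula* for $r^{(m)}$ is a formula $\varphi(\bar x,y)$ with no instance in $r^{(m)}$. If $\bar b\models r^{(m)}|A$ forks with $e$ over $A$, then $\varphi(\bar b,e)$ holds for a forking formula over $A$, of the form $\psi(\bar x,y)\wedge\neg d\psi(y)$.

An extension $(A',r',\Delta')$ of $(A,r,\Delta)$ *excludes* such a $\varphi$ if there are no $\bar b\models r'^{(m)}|A'$ and $e\downarrow_A A'$ satisfying it.

**Lemma 4.1.** *Fix an initial condition and a set $S$ of positive integers. Suppose that, for every extension $(A,r,\Delta)$ and every $m\in S$, each forking formula for $r^{(m)}$ over $A$ is excluded by a further extension. Then there are a chain $(A_k)$ of countable models and a nonalgebraic $r_\infty$ over its union $A_\infty$ such that, for $m\in S$:*

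**(E$_m$)** *If $\bar b\models r_\infty^{(m)}|A_\infty$ and $e\downarrow_{A_k}A_\infty$ for some $k$, then $\bar b\downarrow_{A_\infty}e$.*

*If the initial type is trivial, we can also arrange:*

**(Tr)** *Pairwise independent realizations of $r_\infty|A_\infty$ are independent over $A_\infty$.*

*Proof.* Build successive extensions $(A_n,r_n,\Delta_n)$, with the $\Delta_n$ exhausting all formulas. Use bookkeeping to consider each formula over $A_\infty$ at infinitely many stages.

Suppose that at stage $n$ we consider a forking formula $\varphi$ for $r_n^{(m)}$ over $A_n$, with $m\in S$. Exclude it. By compactness, a single $\psi\in r_{n+1}^{(m)}|A_{n+1}$ rules out $\varphi(\bar x,e)$ for all $e\downarrow_{A_n}A_{n+1}$. Freeze $\psi$.

In the trivial case, suppose we consider $\psi\in r_n^{(m)}|A_n$, where $m\ge2$. By Lemma 3.8 and compactness, there is $\theta\in r_n^{(2)}|A_n$ such that $\bigwedge_{i\ne j}\theta(x_i,x_j)$ implies $\psi$. Freeze $\theta$.

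Let $r_\infty=\bigcup_n r_n|\Delta_n$. It is nonalgebraic and definable over $A_\infty$. By (F5), each local part of $r_\infty^{(m)}$ agrees with that of $r_n^{(m)}$ for large $n$. Thus, for $m\in S$, each of its forking formulas over $A_\infty$ is excluded at arbitrarily late stages. This gives (E$_m$). The second kind of step gives (Tr). ∎

By (F2), if (E$_m$) holds for every $m$, then $r_\infty\perp A_k$ for every $k$, contradicting (∗).

**Theorem 4.2.** *Let $C\subseteq E$ be countable and algebraically closed, and let $u\perp v$ be types over $E$. If $\sigma$ fixes $C$ and $\sigma E\downarrow_C E$, then $u\perp\sigma v$.*

*Proof.* Otherwise let $r_*$ be a finitary common part of $u$ and $\sigma v$. For a conjugate $E'$ of $E$ over $C$, write $u_{E'},v_{E'}$ for the corresponding types.

*Claim 1. If $t$ is a part of $r_*$ with base $B$, and $E'\downarrow_C B$, then $t\not\perp u_{E'}$ and $t\not\perp v_{E'}$.*

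By stationarity, it suffices to find one such $E'$ for each assertion, and we may assume $E\cup\sigma E\subseteq B$. Since $t\not\perp E$, we have $t\not\perp\tau t$, where $\tau$ fixes $E$ and $\tau B\downarrow_E B$. Now $\tau t\le v_{\tau\sigma E}$ and $\tau\sigma E\downarrow_C B$. This proves the assertion for $v$. For $u$, interchange $E$ and $\sigma E$.

*Claim 2. Let $(A,r,\Delta)$ be a condition with $C\subseteq A$ and $r\le r_*$. For every $k$, it has an extension whose type has $k$ pairwise orthogonal conjugates over $A$.*

Take a Morley sequence $(E_i)_{i<\omega_1}$ of $\operatorname{stp}(E/C)$ over $A$, with associated types $u_i\perp v_i$. Put $n=n(\Delta)$. Call $t$ *good* if $t\le u_i$ for at least $kn^2$ indices $i$, and $t\le v_j$ for at least $kn^2$ indices $j$.

By Claim 1, any part of $r$ is nonorthogonal to both $u_i$ and $v_i$ for all but countably many $i$. Repeated use of Lemma 3.1 therefore gives it a good part. By Corollary 3.2 and Lemma 3.6, there is an extension with type $r'\le\{t_1,\dots,t_n\}$, where the $t_a$ are good parts of $r$.

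Assign distinct indices $l(\alpha,\beta,a,b)$ to the quadruples with $\alpha<\beta<k$ and $1\le a,b\le n$. Choose permutations $\pi_\alpha$ of $\omega_1$ such that, for each quadruple:

- $\pi_\alpha$ sends some $i$ with $t_a\le u_i$ to $l(\alpha,\beta,a,b)$;
- $\pi_\beta$ sends some $j$ with $t_b\le v_j$ to the same index.

Each permutation faces fewer than $kn^2$ demands, so distinct source indices can be chosen. Extend the induced permutations of $(E_i)$ to automorphisms over $A$. Then $\pi_\alpha t_a\perp\pi_\beta t_b$ for all $\alpha<\beta$ and all $a,b$. Hence the $\pi_\alpha r'$ are pairwise orthogonal. This proves Claim 2.

Now let $\varphi(\bar x,y)$ be a forking formula for $r^{(m)}$ over $A$. Freeze it. Apply Claim 2 with $k>n(\{\varphi^*\})$, where $\varphi^*$ has $y$ as its object variable. We show that the resulting extension $(A',r',\Delta')$ excludes $\varphi$.

Suppose $\varphi(\bar b,e)$ holds, with $\bar b\models r'^{(m)}|A'$ and $e\downarrow_A A'$. Put $w=\operatorname{stp}(e/A)$ and $B=\bigcup_\alpha\pi_\alpha A'$, and take $e'\models w|B$. By conjugation and nonforking extension, there are $\bar b_\alpha\models(\pi_\alpha r')^{(m)}|B$ with $\varphi(\bar b_\alpha,e')$.

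The $\bar b_\alpha$ are independent over $B$, by orthogonality. Since $\varphi$ is a forking formula for each of their types, $\varphi(\bar b_\alpha,y)\notin w$. This contradicts Lemma 3.5.

Lemma 4.1 now gives (E$_m$) for every $m$, contradicting (∗). ∎

**Corollary 4.3 (descent).** *If $N$ is an a-model and $t\not\perp N$, then $t$ has a part over $N$.*

*Proof.* Passing to a part, assume $t\le q$, where $q$ is over a countable algebraically closed $C\subseteq N$. Choose $\tau$ fixing $C$ such that $\tau t$ is over $N$. We show that $\tau t\le t$.

Otherwise, by Lemma 3.1, $\tau t$ has a part $u\perp t$. Since $u\le q$, we have $u\not\perp C$. Let $E\supseteq C$ be a countable algebraically closed base for $u$ and $t$. Choose $\sigma$ fixing $C$ with $\sigma(E\cup\tau E)\downarrow_C E$. Then $u\not\perp\sigma u$ and $\sigma u\le\sigma\tau t$. So $u\not\perp\sigma\tau t$, contradicting Theorem 4.2. ∎

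**Lemma 4.4.** *If $(A,r,\Delta)$ is a condition with $r$ diffuse, every forking formula $\varphi(x,y)$ for $r$ over $A$ is excluded by some extension.*

*Proof.* Suppose not. List all formulas as $\chi_k(x,z)$, each infinitely often. Build successive extensions $(A_k,r_k,\Delta)$, keeping $\Delta$ fixed, and changing the $\chi_k$-part at step $k$ whenever possible.

By (F5), each local part changes only finitely often. Thus, for each $\chi$ and all large $k$, no extension of $(A_k,r_k,\Delta)$ changes the $\chi$-part. Let $r_\infty$ be the limit type, which is over $A_\infty=\bigcup A_k$.

No stage excludes $\varphi$. By compactness, there are $b\models r_\infty|A_\infty$ and $e\downarrow_A A_\infty$ with $\varphi(b,e)$. Choose $B\supseteq A$ maximal for $e$ subject to
$$B\downarrow_A bA_\infty,\qquad Be\downarrow_A A_\infty.$$
As $b\models r|B$, we have $\operatorname{stp}(e/B)\not\perp r$. Since $r$ is diffuse, (F4) shows that $\operatorname{stp}(e/B)$ has infinite weight.

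Choose a countable $B'\supseteq B$ with $B'\downarrow_B e$, and finite tuples $Z_0,\dots,Z_{n(\Delta)}$ independent over $B'$, each forking with $e$ over $B'$. Arrange $B'\bar Z\downarrow_{Be}bA_\infty$. Then
$$B'\downarrow_A bA_\infty,\qquad B'\bar Ze\downarrow_A A_\infty.$$
By maximality of $B$, each $Z_i$ forks with $b$ over $B'A_\infty$. Choose formulas $\chi^i(x,Z_i,d)$, with $d\in B'A_\infty$, that are true of $b$ but not in $r_\infty$.

Take $k$ so large that $d\in B'A_k$ and no extension of $(A_k,r_k,\Delta)$ changes any $\chi^i$-part. Then $b\models r_k|B'A_k$, and the $Z_i$ are independent over $B'A_k$. Lemma 3.7 gives an extension whose type contains some $\chi^i(x,Z_i,d)$. This changes the $\chi^i$-part, a contradiction. ∎

**Theorem 4.5.** *Every trivial type is orthogonal to every diffuse type.*

*Proof.* Otherwise a finitary common part is both trivial and diffuse. Lemmas 4.1 and 4.4 give a limit satisfying (E$_1$) and (Tr). We derive every (E$_m$).

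Let $\bar b\models r_\infty^{(m)}|A_\infty$ and $e\downarrow_{A_k}A_\infty$. Take a Morley sequence $(\bar b^j)$ in $\operatorname{stp}(\bar b/A_\infty e)$. By (E$_1$), each coordinate of each tuple is independent from $e$ over $A_\infty$. Hence all the coordinates are pairwise independent over $A_\infty$, and by (Tr) they are independent. By (F1), $\bar b\downarrow_{A_\infty}e$. This contradicts (∗). ∎

## 5. Diffuse types have depth zero

Assume NDOP and NDIDIP in §§5–6.

**Theorem 5.1.** *If $N\subseteq M$ are a-models and $\operatorname{tp}(M/N)$ is diffuse, then every nonalgebraic type over $M$ is nonorthogonal to $N$.*

*Proof.* Let $s$ be nonalgebraic with a countable base $c\subseteq M$. Choose a countable $A\subseteq N$ with $c\downarrow_A N$.

Consider countable triples $(B,X,Y)$ such that $B\supseteq A$, $c\downarrow_A B$, and $c,X,Y$ are pairwise independent over $B$. An extension $(B',X',Y')$ is such a triple that enlarges each coordinate and satisfies $XY\downarrow_B B'$. Countable chains have unions. Choose a triple such that
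$$c\downarrow_{BXY}B'X'Y'\quad\text{for all its extensions.}\tag{3}$$

*Claim. $XY$ dominates $cXY$ over $B$.*

Otherwise take a finite $e$ with $e\downarrow_B XY$ and $e\not\downarrow_B cXY$. Choose $B'\supseteq B$ maximal for $e$ subject to
$$B'\downarrow_B cXY,\qquad B'e\downarrow_B XY.\tag{4}$$

The type $\operatorname{stp}(e/B')$ is trivial. If not, there are countable $B_1\supseteq B'$, $U$ and $V$, with $B_1\downarrow_{B'}e$, such that $e,U,V$ are pairwise independent but dependent over $B_1$. Arrange $B_1UV\downarrow_{B'e}cXY$. Then
$$B_1UVe\downarrow_B XY,\qquad B_1U\downarrow_B cXY,\qquad B_1V\downarrow_B cXY.$$
So $(B_1,XU,YV)$ extends $(B,X,Y)$. By (3), $B_1UV\downarrow_B cXY$. Thus $B_1UV$ satisfies (4), contradicting maximality.

Theorem 4.5 now gives $e\downarrow_{B'}c$. Triviality gives $e\downarrow_{B'}cX$ and $e\downarrow_{B'}cY$. So $(B'e,X,Y)$ is an extension, and (3) yields $e\downarrow_B cXY$. This contradiction proves the claim.

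The rest is the classical argument for nontrivial regular types. Conjugating $BXY$ over $\operatorname{acl}(Ac)$, arrange $BXYc\downarrow_A N$. Take an a-model $N'\supseteq NB$ with $N'\downarrow_B cXY$. By the claim and (F3), $c$ lies in a model a-prime over some $N'[X]\cup N'[Y]$.

By NDOP, $s$ is nonorthogonal to $N'[X]$ or to $N'[Y]$. Each of these is independent from $c$ over $N$. By (F2), $s\not\perp N$. ∎

**Corollary 5.2.** *If $N\subseteq N'\subseteq M$ are a-models and $\operatorname{tp}(M/N)$ is diffuse, then $\operatorname{tp}(M/N')\le\operatorname{tp}(M/N)$.*

*Proof.* Let $u\not\perp\operatorname{tp}(M/N')$. By descent, they have a common part over $N'$. By Theorem 5.1 and descent again, they have a common part $t$ over $N$. Some realization of $t|N'$ forks with $M$ over $N'$, hence over $N$. So $t$, and therefore $u$, is nonorthogonal to $\operatorname{tp}(M/N)$. ∎

## 6. The decomposition theorem

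At the root of a tree, requirements involving $N_{\eta^-}$ are void.

**Lemma 6.1.** *Let $(N_\eta)$ be a normal tree with union $U$, and let $N$ be a-prime over $U$.*

- *(a) For $\eta\ne\emptyset$, the union of the nodes at or above $\eta$ is dominated by $a_\eta$ over $N_{\eta^-}$. It is independent over $N_{\eta^-}$ from the union of the other nodes.*
- *(b) Every $t\not\perp N$ has a part that is over some $N_\eta$ and orthogonal to $N_{\eta^-}$.*

*Proof.* (a) This is the usual argument. By finite character, assume the tree finite. Inductively, the cones above the successors of $\eta$ are independent over $N_\eta$ and jointly dominated by the corresponding $a_\nu$. If $X\downarrow_{N_{\eta^-}}a_\eta$, then $X\downarrow_{N_{\eta^-}}N_\eta$. Orthogonality makes $X$ independent over $N_\eta$ from those $a_\nu$, and hence from the whole cone. The independence assertion follows by induction on the length of $\eta$.

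(b) By descent, assume $t$ is over $N$. A countable base for $t$ has an a-isolated type over $U$, with isolating parameters in the union $U_0$ of a countable subtree. Enumerate that subtree as $(\eta_k)$, predecessors first. Put $P_0=N_\emptyset$ and $P_{k+1}=P_k[N_{\eta_{k+1}}]$. By (a) and (F3), each step is a-prime over an independent pair.

Conjugating over $U_0$, we may assume $t$ is over an a-prime model over $\bigcup P_k$. By NDIDIP, $t\not\perp P_k$ for some $k$. Repeated use of descent and NDOP shows that $t\not\perp N_\eta$ for some $\eta$ in the subtree. This conclusion is unaffected by the conjugation. Take $\eta$ minimal and apply descent once more. ∎

We next show that a node can be chosen to leave room for its diffuse types.

**Lemma 6.2.** *Let $B=\emptyset$, or let $B=N^-a$ with $N^-$ an a-model and $a$ an element. Every a-model $M\supseteq B$ contains a model $N_1$, a-prime over $B$, with the following property.*

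*Among the nonalgebraic finitary diffuse types over $N_1$ (orthogonal to $N^-$ in the second case), there is a maximal pairwise orthogonal family $\mathcal P$ each of whose members has an uncountable Morley sequence over $N_1$ in $M$.*

*Proof.* Take any a-prime $N_1$ over $B$ and any such maximal family $\mathcal P$. Let $I$ be an independent set over $N_1$ with $\aleph_1$ realizations of each member. It suffices to show that $N_2=N_1[I]$ is a-prime over $B$, for then $N_2$ embeds in $M$ over $B$.

The model $N_2$ is a-atomic over $B$. This is clear if $B=\emptyset$, and otherwise holds because $a$ dominates $N_2$ over $N^-$. It remains to bound its indiscernible sets.

First, *for every $q$ over $N_1$ there is a base $C\subseteq N_1$ of size $\aleph_1$ with $q|BC\vdash q|N_1$.* Choose $C$ as in (F3a), containing a countable base for $q$ and a Morley sequence of length $\omega_1$ over that base. Suppose $x\models q|BC$ forks over $BC$ with $d\in N_1$. Take a countable base $E\subseteq BC$ for $q$ such that $\operatorname{stp}(d/E)$ isolates the type of $d$ over $BC$ and $d\not\downarrow_E x$. Some $x'\in C$ realizes $q|E$. A conjugate of $d$ over $\operatorname{acl}(E)$ then forks with $x'$ over $E$, contradicting isolation.

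Now suppose $J\subseteq N_2$ is $B$-indiscernible of size $\aleph_2$. After deleting countably many members, it is a Morley sequence over $BD$ of a nonalgebraic type $t$ with countable base $D$. Apply the preceding paragraph to $q=\operatorname{tp}(DJ_0/N_1)$, where $J_0\models t^{(\omega)}|N_1D$. After deleting $\aleph_1$ members, $J$ is Morley over $BCD$, and hence over $N_1D$.

Choose $I_0\subseteq I$ of size at most $\aleph_1$, containing all members whose types are nonorthogonal to $t$, with $D\downarrow_{N_1I_0}I$. After another deletion, $J$ is Morley over $N_1DI_0$. By orthogonality, it is Morley over $N_1DI$. This contradicts (F3a) for $N_2$ over $N_1I$. ∎

### Proof of Theorem A

Fix an a-model $M$.

**Step 1: the skeleton.** Build a normal tree in $M$ level by level. At $\eta$, choose a maximal independent set of elements $a_\nu\in M$ whose types over $N_\eta$ have weight one and are orthogonal to $N_{\eta^-}$. Choose every node by Lemma 6.2, with associated family $\mathcal P_\eta$. Let $U$ be the union of this *skeleton*, and let $N\subseteq M$ be a-prime over $U$.

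*The type $\operatorname{tp}(M/N)$ is diffuse.* Otherwise it is nonorthogonal to a finitary weight-one type $w$. By Lemma 6.1, there is a minimal $\eta$ with $w\not\perp N_\eta$. By (F2), $w$ is nonorthogonal to a conjugate $w'$ over $N_\eta$. By (F4), $w\le w'\le w$, so $w'\perp N_{\eta^-}$ and $M$ realizes $w'|N$. This contradicts maximality at $\eta$.

Let $\mathcal Q$ be the set of nonalgebraic finitary diffuse types that are over some $N_\eta$ and orthogonal to $N_{\eta^-}$. By Lemma 6.1, every diffuse type nonorthogonal to $N$ has a part in $\mathcal Q$. For $p\in\mathcal Q$ at the node $\eta$,
$$p\perp\operatorname{tp}(N/N_\eta).\tag{5}$$
Indeed, by Lemma 6.1(a), $N$ is dominated over $N_\eta$ by a product of weight-one types and a type over $N_{\eta^-}$.

**Step 2: dimensions.** For $t\in\mathcal Q$, a *$t$-family* is an independent set over $N$ of realizations of $t|N$ in $\mathfrak C$, each forking with $M$ over $N$. Let $d(t)$ be the least size of a maximal $t$-family.

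There is $C_t\subseteq M$, of size at most $d(t)+\aleph_0$, such that
$$t\perp\operatorname{tp}(M/N')\quad\text{for every a-model }N'\text{ with }NC_t\subseteq N'\subseteq M.\tag{6}$$
To see this, take a maximal family $\mathcal X$ of size $d(t)$, and choose $C_t$ with $\mathcal X\downarrow_{NC_t}M$. If $x\models t|N'$ forks with $M$ over $N'$, arrange $x\downarrow_M\mathcal X$. Then $x\downarrow_N\mathcal X$, contradicting maximality.

Also $d(t)\ge\aleph_1$. For $t$ is nonorthogonal to some $p\in\mathcal P_\eta$, and by (5), $M$ contains an uncountable Morley sequence of $p$ over $N$. If $C_t$ were countable, $M$ would realize $p|N[C_t]$, contrary to (6).

Call $t\in\mathcal Q$ *homogeneous* if $d(t')\ge d(t)$ for all its parts $t'\in\mathcal Q$. Minimizing $d$ shows that every member of $\mathcal Q$ has a homogeneous part. Choose a maximal pairwise orthogonal family $(p_j)$ of homogeneous types. Put $\lambda_j=d(p_j)$, and enumerate $C_j=C_{p_j}$ in order type at most $\lambda_j$. By Corollary 3.2(a),
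$$\operatorname{tp}(M/N)\le\{p_j\}_j.\tag{7}$$

**Step 3: absorbing a countable tuple.** Let $I\subseteq M$ be an independent set over $N$ of realizations of the $p_j$, and let $I_j$ be the subset realizing $p_j$. Let $P=N[I]\subseteq M$. Call $j$ and $p_j$ *open* if $|I_j|<\lambda_j$. Assume that $C_j\subseteq P$ for every $j$ that is not open.

*Claim. For every countable $c\subseteq M$ there is a countable $J\subseteq M$, independent over $P$ and realizing open types over $P$, such that $c$ lies in some $P[J]\subseteq M$.*

Let $\mathcal O$ be the set of open types. By Corollary 5.2 and (7), every part of $\operatorname{tp}(c/P)$ is nonorthogonal to some $p_j$. By (6), this $p_j$ is open. Hence $\operatorname{tp}(c/P)\le\mathcal O$.

By Corollary 3.4, there is in $\mathfrak C$ an independent set $J$ of realizations of open types over $P$ such that $\operatorname{tp}(c/PJ)$ is a-isolated. We may take $J$ countable. Fix $P'=P[c]\subseteq M$. Conjugating over $Pc$, we may assume $P'\subseteq P[J]$. By Corollary 5.2,
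$$t:=\operatorname{tp}(J/P')\le\mathcal O.$$
It suffices to realize $t|P'$ in $M$. For such a realization $J$, any $P[Jc]\subseteq M$ is a-prime over $PJ$ by (F3b).

Suppose $M$ omits $t|P'$. Lemma 3.3 gives $s\not\perp t$ and a countable $A$ with $s\perp\operatorname{tp}(M/P'')$, where $P''=P'[A]\subseteq M$. Then $s\not\perp p_j$ for some open $j$. Take a common part $t'\in\mathcal Q$ of $s$ and $p_j$. By homogeneity, there is a $t'$-family $\mathcal X$ of size $\lambda_j$.

Delete fewer than $\lambda_j$ members so that $\mathcal X\downarrow_N I_j$. By orthogonality, $\mathcal X\downarrow_N I$. By domination, $\mathcal X\downarrow_N P$. Two further countable deletions, each followed by domination, give $\mathcal X\downarrow_N P'$ and then $\mathcal X\downarrow_N P''$.

Since $\lambda_j$ is uncountable, some member remains. It realizes $t'|P''$ and forks with $M$ over $P''$. But $t'\le s$ and $s\perp\operatorname{tp}(M/P'')$. This contradiction proves the claim.

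**Step 4: iteration.** Starting with $I^0=\emptyset$ and $P^0=N$, build increasing sets $I^\xi$ and models $P^\xi=N[I^\xi]\subseteq M$. At limits, take the union of the sets and an a-prime model over the union of the models. This is legitimate by (F3c).

If $P^\xi\ne M$, apply Step 3 to the tuple consisting of:

- one element of $M\setminus P^\xi$;
- if $\xi$ is a successor, the first element of $C_j\setminus P^\xi$, when there is one, for each of the countably many $j$ used at the preceding stage.

Add the resulting $J$ to $I^\xi$, and put $P^{\xi+1}=P^\xi[J]$.

The hypothesis of Step 3 persists. If $|I^\xi_j|\ge\lambda_j$, then $j$ was used at $\lambda_j$ earlier stages, since each stage is countable and $\lambda_j$ is uncountable. All but at most one of these were followed by a completed stage that inserted the first missing element of $C_j$. Hence $C_j\subseteq P^\xi$.

The process ends with $M=N[I]$ for an independent set $I$ of realizations of the $p_j$.

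By (5), every elementary embedding of $N$ over $U$ remains elementary when extended by the identity on $I$. Thus $M$ is a-prime over $UI$. For each $a\in I_j$, attach a leaf $N_\eta[a]$ at the node $\eta$ of $p_j$. This gives a normal tree, with union $V$.

By Lemma 6.1(a) and stationarity, $V$ embeds over $UI$ in every a-model containing $UI$. So an a-prime model over $V$ is a-prime over $UI$, and is therefore isomorphic to $M$. ∎

The proof gives more: in the decomposition, every non-leaf other than the root comes from a weight-one type.

## 7. Proof of Theorem B

Put $\mu=2^{\aleph_0}$.

### 7.1. The upper bound

Consider the types over $\emptyset$ of finite chains $(A_0,\dots,A_k)$ of enumerated countable models satisfying the requirements in the definition of "deep". They form a Borel subset of a Polish space.

Indeed, being a chain of models is Borel by the Tarski–Vaught test. The definitions of $p=\operatorname{tp}(A_{i+1}/A_i)$ depend in a Borel way on the type of the chain. For nonalgebraic $p$:

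- $p\not\perp A_{i-1}$ iff, for some $m$ and some forking formula $\varphi$ for $p^{(m)}$ over $A_i$, the conditions $\bar b\models p^{(m)}|A_i$, $e\downarrow_{A_{i-1}}A_i$ and $\varphi(\bar b,e)$ are consistent.
- $p$ fails to have weight one iff, for some forking formulas $\varphi,\varphi'$ for $p$ over $A_i$, there are a model $B\supseteq A_i$, a tuple $c\models p|B$, and $e\downarrow_B e'$ with $\varphi(c,e)\wedge\varphi'(c,e')$.

In the second item, name $B$ by a predicate and express independence by finite satisfiability. Both items are then countable disjunctions of first-order consistency statements, and so are Borel by compactness.

If $T$ is shallow, proper extension of these chains is a well-founded Borel relation. Every well-founded analytic relation has countable rank [K, Theorem 31.1]. Let $\gamma<\omega_1$ be its rank.

Every skeleton has rank at most $\gamma$. Otherwise some countable subtree is ill-founded or has rank greater than $\gamma$. On that subtree, choose increasing countable models $A_\eta\subseteq N_\eta$ with $a_\eta\in A_\eta$ and $A_\eta\downarrow_{A_{\eta^-}}N_{\eta^-}$. Each $\operatorname{tp}(A_\eta/A_{\eta^-})$ is dominated by the type of $a_\eta$. It therefore has weight one and the required orthogonality. This maps the subtree into the chains above, preserving proper extension, a contradiction.

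Thus all our decompositions have rank at most $\gamma+1$. Put $\theta=|\alpha|+\mu$. By induction on countable $\beta$, there are at most $\beth_{\beta+1}(\theta)$ isomorphism types of trees above a given node with rank at most $\beta$ and at most $\aleph_\alpha$ nodes.

For the induction, note that there are at most $\beth_\beta(\theta)$ possibilities for a successor together with its cone. By independence and stationarity, the tree is determined by their multiplicities, and each multiplicity has at most $\theta$ possible values.

Theorem A and the uniqueness of a-prime models now give Theorem B(1).

### 7.2. Many models

We quote two theorems of Shelah.

- If $T$ is unstable and $\lambda=\lambda^{\aleph_1}$ is infinite, then $I_a(\lambda,T)=2^\lambda$ [Sh4, Theorem 1.2]. The models there are even $\aleph_1$-resplendent.
- If $T$ is stable, NDOP fails and $\lambda=\lambda^{\aleph_0}>\mu$, then $I_a(\lambda,T)=2^\lambda$ [Sh, Theorem X.2.5].

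The two remaining cases follow the methods of [Sh1]. We give proofs for our definitions. Assume $T$ is stable and $\lambda=\lambda^{\aleph_0}>\mu^+$.

**Lemma 7.1.** *Let $U=\bigcup_iB_i$, where $|B_i|\le\theta$, $\theta$ is infinite, and each $B_i$ is independent from $B_{<i}$ over countably many earlier steps. Let $J$ be a Morley sequence of a nonalgebraic $t$ over a countable base $D$. Suppose $t\not\perp\operatorname{stp}(B_i/B_{<i})$ for at most $\kappa$ indices.*

*After deleting at most $\kappa+\theta$ members, $J$ is Morley over $DU$. In particular, if $J$ lies in an a-prime model over $U$, then $|J|\le\kappa+\theta+\aleph_1$.*

*Proof.* Choose a set $\Sigma$ of at most $\kappa+\aleph_0$ indices, containing the exceptional ones and closed under the countable supports, with $D\downarrow_{B_\Sigma}U$. Make $J$ Morley over $DB_\Sigma$ by deletion. Add the remaining steps in order. Each realizes the nonforking extension of a type orthogonal to $t$, so $J$ remains Morley. The last assertion follows from (F3a). ∎

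**The deep case.** Let $(A_n)$ witness depth. For nonempty $S\subseteq\lambda\setminus\{0\}$, take a well-founded tree as follows. The root has $\lambda$ successors of each rank in $S$, and no others. Every other node of rank $\gamma$ has $\lambda$ successors of each rank below $\gamma$.

Place independent copies $A_\eta$ of the chain along this tree, and let $M_S$ be a-prime over their union. It has size $\lambda$. Let $p_\eta$ be the copy over $A_\eta$ of the next type in the chain. By (F2), the $p_\eta$ are pairwise orthogonal.

A copy $\bar B=(B_0,\dots,B_n)$ in $M_S$ of $(A_0,\dots,A_n)$, with $B_0=A_0$, likewise has a next type $p_{\bar B}$. Define $\rho(\bar B)\ge\gamma$ to mean that, for each $\beta<\gamma$, there are $\lambda$ independent realizations $B'$ of $p_{\bar B}|B_n$ in $M_S$ with $\rho(\bar BB')\ge\beta$. The chain ending at $A_\eta$ has $\rho\ge\operatorname{rk}(\eta)$.

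*Claim. If $\rho(\bar B)\ge\gamma\ge1$, then $p_{\bar B}\not\perp p_\eta$ for a unique $\eta$, and $\operatorname{rk}(\eta)\ge\gamma$.*

Lemma 7.1 gives a non-leaf $\eta$, and weight one gives uniqueness. Argue by induction on $\gamma$, and let $1\le\beta<\gamma$. Let $V$ be the union of the nodes not strictly above $\eta$. By Lemma 7.1, some $B'$ with $\rho(\bar BB')\ge\beta$ is independent from $V$ over $B_n$. Then $p_{\bar BB'}\perp V$. So the node given by induction for $\bar BB'$ is strictly above $\eta$ and has rank at least $\beta$. This proves the claim.

For $B\models p_\emptyset|A_0$ in $M_S$, write $\rho(B)$ for $\rho(A_0,B)$. If $\rho(B)\ge1$, its node $\eta$ is not the root, and $B\not\downarrow_{A_0}A_\eta$ by (F2). The first-level node $A_i$ below $A_\eta$ dominates $A_\eta$ over $A_0$. Hence $B\not\downarrow_{A_0}A_i$, and
$$\rho(B)\le\operatorname{rk}(i)=\rho(A_i).$$
By weight one, $B$ forks with no other first-level node.

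It follows that $S$ is the set of values $\rho(B)\ge1$ for which no realization of $p_\emptyset|A_0$ in $M_S$ forking with $B$ has a larger value. So $(M_S,A_0)$ determines $S$. There are only $\lambda$ choices for the image of $A_0$, and hence $I_a(\lambda,T)=2^\lambda$.

**The case where NDIDIP fails.** Take a witnessing chain of a-models of size at most $\mu$, with a type $p$ over the a-prime limit that is orthogonal to every member. Place independent copies $N_\eta$ of the chain along $\lambda^{<\omega}$. For each $\eta\in\lambda^\omega$, freely add a copy $N_\eta$ of the limit, with its type $p_\eta$. Independence gives:

- (i) $p_\eta\perp N_\nu$ for every $\nu\ne\eta$.
- (ii) For countable $D$, all but $\mu$ branches $\eta$ satisfy $N_\eta\downarrow_{N_{\eta|k}}D$ for some $k$.

For (ii), note that $D$ is independent from the system over a countable subtree, which has at most $\mu$ branches.

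If $\lambda$ is regular, use the single pair $(\lambda_0,\kappa_0)=(\lambda,\mu^+)$. If $\lambda$ is singular, choose regular cardinals $\lambda_i=\kappa_i>\mu+\sup_{j<i}\lambda_j$, cofinal in $\lambda$. For each $\delta<\lambda$ of cofinality $\omega$, fix an increasing sequence $\eta_\delta$ converging to it.

Let $S_i$ be sets of such ordinals in $(\sup_{j<i}\lambda_j,\lambda_i)$. Freely add to the system:

- $\lambda$ realizations of every nonalgebraic finitary type over every finite node;
- $\kappa_i$ realizations of $p_{\eta_\delta}$ for each $\delta\in S_i$.

Let $M_{\bar S}$ be a-prime over the result. It has size $\lambda$.

Call a type over a model *$\kappa$-large* if the model contains a Morley sequence of it of length $\kappa$ over a countable base. For $\kappa>\mu$, a type over an a-model that is nonorthogonal to a $\kappa$-large type has a $\kappa$-large part. Indeed, conjugate a common part into the model, and choose an a-submodel of size at most $\mu$ containing all the bases. Then apply Corollary 3.4 to $\kappa$ disjoint uncountable blocks of the Morley sequence.

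Let $f:M_{\bar S}\to M_{\bar S'}$ be an isomorphism, let $\delta\in S_i$, and put $t=f(p_{\eta_\delta})$. This type is $\kappa_i$-large. By (i) and Lemma 7.1, it has no $\kappa_i^+$-large part. So it is orthogonal to all finite nodes, and to $p_{\eta_\varepsilon}$ for $\varepsilon\in S'_j$ with $j>i$. By (ii), it is orthogonal to all but $\mu$ limit nodes.

Lemma 7.1 now gives $h(\delta)\in S'_i$ with $t\not\perp p_{\eta_{h(\delta)}}$, since otherwise fewer than $\kappa_i$ steps would be nonorthogonal to $t$. The map $h$ is countable-to-one, because the types $f(p_{\eta_\delta})$ are pairwise orthogonal.

Put $U_\alpha=\bigcup\{N_\nu:\nu\in\alpha^{<\omega}\}$. For a club of $\delta<\lambda_i$:

- $h^{-1}(\varepsilon)\subseteq\delta$ for all $\varepsilon<\delta$;
- $f(U_\delta)\downarrow_{U_\delta}U_{\lambda_i}$;
- for each $\nu\in\delta^{<\omega}$, there is $\alpha<\delta$ with $f^{-1}(N_\nu)\downarrow_{U_\alpha}U_{\lambda_i}$.

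Suppose such a $\delta$ lies in $S_i\setminus S'_i$. Then $\varepsilon=h(\delta)>\delta$. Let $\nu$ be the longest initial segment of $\eta_\varepsilon$ in $\delta^{<\omega}$. The second property and domination give
$$N_{\eta_\varepsilon}\downarrow_{N_\nu}f(U_\delta).$$
Let $K=\bigcup_kN_{\eta_\delta|k}\subseteq U_\delta$. By the third property, $f(K)\downarrow_F N_\nu$, where $F=f(N_{\eta_\delta|k})$ and $k$ is large. Hence $f(K)\downarrow_F N_{\eta_\varepsilon}$. By domination, $f(N_{\eta_\delta})\downarrow_F N_{\eta_\varepsilon}$. As $t\perp F$, this gives $t\perp p_{\eta_\varepsilon}$, a contradiction.

By symmetry, every $S_i\triangle S'_i$ is nonstationary. Splitting stationary sets gives $2^{\lambda_i}$ inequivalent choices for each $S_i$. We obtain $\prod_i2^{\lambda_i}=2^\lambda$ nonisomorphic a-models. This completes the proof of Theorem B. ∎
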